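\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\nr}[1]{\Vert #1\Vert}
\newcommand{\dd}{\mathrm d}
\newcommand{\Oc}{\mathcal O}\newcommand{\Ec}{\mathcal E}
\newcommand{\rr}{\mathsf r}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}{\smallskip\noindent$\bullet$\quad}

\begin{document}

\title[Controllability of density-dependent fluids]{Small-time global controllability of the density-dependent Navier--Stokes equations}
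\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the incompressible Navier--Stokes equations with variable density on the torus of dimension two or three, with controls acting in an arbitrary open set. Any smooth state, whatever its size and its density contrast, can be driven in any positive time exactly to a homogeneous fluid at rest, and approximately to any other state. The proof uses high-frequency potential flows which are exponentially small where the density varies, and a cloud of weak point sources which spreads threads of homogeneous fluid through the torus.
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the global controllability of a viscous incompressible fluid whose density is not constant. Let $d\in\{2,3\}$, $\T^d=\R^d/\Z^d$ and $\nu>0$, and let $\omega$ be a non-empty open subset of $\T^d$. The density $\rho$, the velocity $u$ and the pressure $p$ satisfy, on $(0,T)\times\T^d$,
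\begin{equation}\label{eq-NS}
\begin{cases}
\partial_t\rho+u\cdot\nabla\rho=g,\\
\rho(\partial_tu+u\cdot\nabla u)-\nu\Delta u+\nabla p=f,\\
\Div u=0.
\end{cases}
\end{equation}
A \emph{state} is a pair $(\rho,u)$ of class $C^\infty$ on $\T^d$ with $\rho>0$ and $\Div u=0$. A \emph{controlled trajectory} is a solution of \eqref{eq-NS} such that $\rho$ is positive and Lipschitz, $u\in L^2(0,T;H^2)\cap H^1(0,T;L^2)$, and the controls $g\in L^\infty$ and $f\in L^2$ vanish outside $[0,T]\times\omega$. Without $g$, the distribution function of $\rho$ would be conserved. This control is the interior counterpart of prescribing the density of an incoming fluid.

\begin{definition}
\begin{enumerate}[\rm(i)]
\item The system \eqref{eq-NS} is \emph{globally exactly controllable to homogeneous flows} in time $T$ if, for any state $(\rho_0,u_0)$ and any smooth solution $(\rho_*,u_*)$ on $[0,T]$ with $f=0$, $g=0$ and $\rho_*$ a positive constant, some controlled trajectory goes from $(\rho_0,u_0)$ at time $0$ to $(\rho_*,u_*(T))$ at time $T$.
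\item It is \emph{globally approximately controllable} in time $T$ if, for any states $(\rho_0,u_0)$, $(\rho_1,u_1)$ and any $\eta>0$, some controlled trajectory starting from $(\rho_0,u_0)$ satisfies
\[
\nr{\rho(T)-\rho_1}_{L^2}+\nr{u(T)-u_1}_{L^2}\leq\eta.
\]
\end{enumerate}
\end{definition}

For a constant density these questions go back to J.-L.~Lions. Local results follow from Carleman estimates \cite{FI,Im,FGIP}. Global results rely on Coron's return method \cite{Coron}, in which a large potential flow carries the fluid through the control region. On the torus, the following is known.

\begin{theorem}[\cite{CF} for $d=2$, \cite{FI}]\label{th-FI}
Let $T>0$ and let $(\rho_*,u_*)$ be as above. For any smooth divergence-free $u_0$, there is a controlled trajectory with $\rho\equiv\rho_*$, $u(0)=u_0$ and $u(T)=u_*(T)$.
\end{theorem}

The method has been carried over to walls with a Navier condition \cite{CMS} and, with a small additional distributed force, to a rectangle with no-slip walls \cite{CMSZ}. Global results are also available for several systems in which a fluid of constant density is coupled with scalar quantities, such as the Boussinesq system \cite{FI,CFLMS,Rissel} and chemotaxis--fluid models \cite{TY}.

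Much less is known when the density varies. Controllability questions for \eqref{eq-NS} are raised in the survey \cite{FC}. The closest result to ours is due to Badra, Ervedoza and Guerrero \cite{BEG}. In a bounded planar domain with boundary controls, they prove exact controllability to a smooth trajectory whose flow empties the domain, provided that the initial density and velocity are close to those of this trajectory. We are not aware of a small-time result for large data in any geometry.

The obstacle is easy to describe. The return method uses velocities of size $\e^{-1}$ during a time $\e$. In this scaling the viscosity and the initial velocity become small, but the variations of the density do not. A potential flow is then far from being a solution, since it creates a torque $\nabla\rho\wedge\nabla p$ of size $\e^{-2}$. Nevertheless, we prove the following two results.

\begin{theorem}\label{th-main}
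Let $d\in\{2,3\}$. For any non-empty open set $\omega$ and any $T>0$, the system \eqref{eq-NS} is globally exactly controllable to homogeneous flows in time $T$. In particular, any state can be driven to $(\rho_*,0)$, for any constant $\rho_*>0$.
\end{theorem}

\begin{theorem}\label{th-approx}
Under the same assumptions, \eqref{eq-NS} is globally approximately controllable in time $T$.
\end{theorem}

There is no restriction on $u_0$ or on $\max\rho_0/\min\rho_0$, and the trajectories are strong solutions also when $d=3$. We do not treat vacuum or uncontrolled walls, and targets with non-constant density are only reached approximately.

One step of our proof has a parallel in the work of Dard\'e and Royer on Kolmogorov-type equations \cite{DR}. They locate a critical time by comparing two exponential rates in a large Fourier parameter. In particular, their modes $e^{inx}\psi_n(y)$ are exponentially small at the boundary, so that they remain invisible there even after multiplication by an exponential of lower rate. In \cite{DR} this prevents observability. Here a similar effect hides a violent flow from the density gradient. Inside a ball of homogeneous fluid we create a harmonic mode of angular frequency $N$. Using it to move a force outwards by a distance $a$ costs $e^{CaN}$, while its decay gains a factor $e^{-N/3}$ at the edge of the ball. The gain wins when $a$ is below a fixed threshold. By iteration, \emph{any region of homogeneous fluid connected to $\omega$ is as good as a control region}, however thin it is. The second half of the proof creates such a region, of small volume but present everywhere.

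Other ingredients have known origins. Besides the return method, harmonic flows are used to move prescribed portions of a fluid in \cite{GH}. The gradual enlargement of the set of available forces, by means of impulses and relaxation, is in the spirit of \cite{AS}. The size of our sources for $d=3$ is suggested by the critical size in the homogenization of perforated domains \cite{Allaire}.

\begin{remark}
Let $\Omega\subset\R^d$ be a smooth bounded domain with connected boundary. A smooth state on $\overline\Omega$ extends to a large torus, in which we can take $\omega$ away from $\overline\Omega$. After rescaling and restriction, both theorems hold in $\Omega$ with controls on $\partial\Omega$.
\end{remark}

\subsection*{Outline of the paper}
In Section \ref{sec-strategy} we state two propositions and deduce the theorems from them. The first one, on the transfer of forces through a homogeneous region, is proved in Section \ref{sec-transfer}. The second one, on the spreading of the homogeneous fluid, is proved in Section \ref{sec-cloud}.

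\section{Strategy of the proof}\label{sec-strategy}

Dividing the density by a constant and rescaling time, we may assume that $\rho_*=\nu=1$. After translating and shrinking $\omega$, we may also assume that it is a small ball $B(0,r_0)$.

\subsection{A level set formulation}

We need the density to be exactly $1$ in some regions, and we need this to survive small perturbations. To this end we write $\rho$ as a function of an unknown $Y=(Y_1,Y_2)\in\R^2$. Let $\kappa\in C^\infty(\R,[0,1])$ be equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,+\infty)$. Let $\varpi\in C^\infty(\R)$ be positive, constant near $-\infty$ and near $+\infty$, and equal to the identity on the ranges of $\rho_0$ and (for Theorem \ref{th-approx}) of $\rho_1$. We set
\[
\varrho(Y)=1+\kappa(Y_1)\big(\varpi(Y_2)-1\big).
\]
Then $0<\rho_-\leq\varrho\leq\rho_+$ for some constants $\rho_\pm$, all the derivatives of $\varrho$ are bounded, $\varrho(Y)=1$ when $Y_1\geq0$, and $\rho_0=\varrho(-1,\rho_0)$. We consider the system
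\begin{equation}\label{eq-Y}
\begin{cases}
\partial_tY+u\cdot\nabla Y=\gamma,\\
\varrho(Y)(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla p=f,\\
\Div u=0,
\end{cases}
\end{equation}
with controls $(\gamma,f)$, and we always write $\rho=\varrho(Y)$.

\begin{definition}
Let $\Oc_Y$ be the set of $(t,x)\in[0,T]\times\T^d$ such that $x\in\omega$, or $x$ can be joined to $\omega$ by a path on which $Y_1(t,\cdot)>0$. A smooth solution of \eqref{eq-Y} on $[0,T]$ is \emph{admissible} if the supports of $\gamma$ and $f$ are contained in $\Oc_Y$.
\end{definition}

Since paths are compact, $\Oc_Y$ is relatively open, and
\begin{equation}\label{eq-open}
\text{a compact subset of $\Oc_Y$ lies in $\Oc_{\tilde Y}$ whenever $\nr{\tilde Y-Y}_{L^\infty}$ is small enough.}
\end{equation}
An admissible solution gives a solution of \eqref{eq-NS} with $g=\nabla\varrho(Y)\cdot\gamma$. This function vanishes where $Y_1>0$, so it is supported in $[0,T]\times\omega$. Only the force $f$ may act outside $\omega$.

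\subsection{Forces acting in the homogeneous fluid}

The first proposition removes this defect.

\begin{proposition}\label{prop-transfer}
Let $(Y,u)$ be an admissible solution on $[0,T]$ and $\eta>0$. There is an admissible solution $(\tilde Y,\tilde u)$ with the same initial data, whose force is supported in $[0,T]\times\omega$, and such that
\begin{equation}\label{eq-close}
\sup_{t\in[0,T]}\nr{\tilde Y(t)-Y(t)}_{H^4}+\nr{\tilde u(T)-u(T)}_{H^3}\leq\eta.
\end{equation}
In particular, $(\varrho(\tilde Y),\tilde u)$ is a controlled trajectory.
\end{proposition}

The proof goes through impulsive forces. For a vector field $m$ we set
\[
K_\rho m=\rho^{-1}(m-\nabla\pi),\qquad\text{where}\quad\Div\big(\rho^{-1}(m-\nabla\pi)\big)=0.
\]
The operator $K_\rho$ vanishes on gradients, and $v\mapsto K_\rho(\rho v)$ is the orthogonal projection of $L^2(\rho\,dx)$ on divergence-free fields. By elliptic regularity, $K_\rho$ is bounded on $H^j$ for $0\leq j\leq4$, with a bounded and Lipschitz dependence on $\rho\geq\rho_-$ in bounded subsets of $H^4$.

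Let $G$ be smooth in $x$ and piecewise smooth in $t$. In a solution of \eqref{eq-Y} with force $f+\partial_tG$, it is understood that $Y$ is continuous in time and that $u$ jumps by $K_\rho m$ whenever $G$ jumps by $m$.

\begin{lemma}\label{lem-stab}
Let $(\bar Y,\bar u)$ be a smooth solution of \eqref{eq-Y} on $[0,T]$ with controls $(\gamma,f)$, and let $M_0>0$. There exist $\eta_0,C>0$ with the following property. Consider smooth data $(Y,u)(t_0)$ at some time $t_0\in[0,T)$, and $G$ as above with $G(t_0)=0$ and $\sup_t\nr{G(t)}_{H^4}\leq M_0$. Assume that
\[
\eta:=\nr{(Y-\bar Y)(t_0)}_{H^4}+\nr{(u-\bar u)(t_0)}_{H^3}+\nr G_{L^2(t_0,T;H^4)}\leq\eta_0.
\]
Then the solution with controls $(\gamma,f+\partial_tG)$ exists on $[t_0,T]$, and satisfies there
\[
\nr{Y-\bar Y}_{H^4}+\nr{u-\bar u-K_\rho G}_{H^3}\leq C\eta.
\]
\end{lemma}

\subsection{Forces acting everywhere}

The second proposition shows that a solution driven by an arbitrary force can be followed by an admissible one. The approximation is now in a weak norm, since the density is modified along thin threads.

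\begin{proposition}\label{prop-cloud}
Let $(\bar Y,w)$ be a smooth solution of \eqref{eq-Y} on $[0,T]$ with controls $(\gamma,F)$. Let $t_1\in(0,T)$ and let $I\subset(t_1,T)$ be a compact interval. Assume that $\bar Y_1(0,0)>0$, that $\gamma$ is supported in $[0,T]\times\omega$ with $\gamma_1\geq0$, that $F=0$ for $t\leq t_1$, and that $w$ does not depend on $x$ for $t\in I$. Then for any $\eta>0$ there exist an admissible solution $(Y,u)$ with the same initial data and a smooth vector field $\hat u$ such that
\begin{enumerate}[\rm(i)]
\item $\nr{Y(T)-\bar Y(T)}_{L^2}+\nr{\hat u(T)-w(T)}_{L^2}\leq\eta$,
\item $\partial_tY+\hat u\cdot\nabla Y=\gamma$, and $|\hat u-w|\leq\eta$ on $I\times\T^d$,
\item $\hat u-u$ is supported in $\Oc_Y$.
\end{enumerate}
\end{proposition}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems \ref{th-main} and \ref{th-approx}, assuming Propositions \ref{prop-transfer}, \ref{prop-cloud} and Lemma \ref{lem-stab}]
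\leavevmode

\step We first create some homogeneous fluid. We solve \eqref{eq-Y} without controls on a short interval $[0,t_*]$, $t_*<T/4$, from $Y=(-1,\rho_0)$ and $u=u_0$ (see Proposition \ref{prop-wp}). Then we replace $Y_1\equiv-1$ by $-1+2t\chi_*(x)/t_*$, where $\chi_*\geq0$ is smooth, $\chi_*(0)=1$, and $\chi_*$ is supported in a ball $B_*\subset\omega$ which we can take as small as we like. With $Y_2$, $u$ and $p$ unchanged, this is a solution of \eqref{eq-Y} with controls supported in $B_*$. Let $(Y^0,u^0)$ be its value at $t_*$. We have $Y_1^0\geq-1$, with equality outside $B_*$, and $Y_1^0(0)=1$. We take $t_*$ as the new origin of time.

\step Let $T'>0$. We choose $t_1\in(0,T')$ small, a non-trivial compact interval $I\subset(t_1,T')$, and a smooth divergence-free field $w$ on $[0,T']$ as follows. On $[0,t_1]$ it is the velocity of the uncontrolled solution issued from $(Y^0,u^0)$. On $I$ we have $w(t,x)=X'(t)$, where the curve $X(I)$ is $\frac{r_0}4$-dense in $\T^d$. In the case of Theorem \ref{th-approx} we also require $w(T')=u_1$.

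Let $x(t)$ be an integral curve of a field $\hat u$ such that $|\hat u-w|\leq\min(1,r_0/(8T'))$ on $I\times\T^d$. Then $x(t)-X(t)$ varies by at most $r_0/8$ on $I$, so $|x(t)|\leq3r_0/8$ for some $t\in I$. Since its speed is bounded on $I$, the curve spends during $I$ at least a time $\tau>0$ in $B(0,r_0/2)$, where $\tau$ depends neither on $\hat u$ nor on the curve. Let $\chi\in C_0^\infty((t_1,T')\times\omega)$ be non-negative and equal to $2/\tau$ on $I\times B(0,r_0/2)$. For all these curves,
\begin{equation}\label{eq-sweep}
\int_0^{T'}\chi(t,x(t))\,dt\geq2.
\end{equation}
Given $\gamma$ supported in $\supp\chi$ with $\gamma_1\geq0$, we define $\bar Y$ by $\partial_t\bar Y+w\cdot\nabla\bar Y=\gamma$ and $\bar Y(0)=Y^0$. We extend smoothly the pressure of the uncontrolled solution and define $F$ by the momentum equation. Then Proposition \ref{prop-cloud} applies on $[0,T']$.

\step For Theorem \ref{th-main} we take $T'=T/4$ and $\gamma=(\chi,0)$. Let $(Y,u)$ be given by Proposition \ref{prop-cloud} with $\eta$ small. By (ii) and \eqref{eq-sweep}, we have $Y_1(T')\geq1$ on the whole torus. We extend $(Y,u,p)$ smoothly up to the instant which was originally $T/2$, in such a way that $Y_1$ stays positive, $u$ stays divergence-free, and the final velocity is $u_*(T/2)$. With $(\gamma,f)$ defined by \eqref{eq-Y}, this extension is admissible. Proposition \ref{prop-transfer} gives a controlled trajectory for which, at this instant, $\tilde Y_1>0$ everywhere. So its density is exactly $1$, and its velocity is arbitrarily close to $u_*(T/2)$ in $H^3$. We conclude on $[T/2,T]$ with Theorem \ref{th-FI}, of which only the local version is needed.

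\step For Theorem \ref{th-approx} we take $T'=T-t_*$ and $\gamma_1=0$. Along each integral curve $x(t)$ of $w$ we set
\[
\gamma_2(t,x(t))=\chi(t,x(t))\,\frac{\rho_1(x(T'))-Y_2^0(x(0))}{\int_0^{T'}\chi(t',x(t'))\,dt'}.
\]
Then $\bar Y_2(T')=\rho_1$, and $\varrho(\bar Y(T'))=\rho_1$ outside a set of measure $|B_*|$. Let $(Y,u)$ and $\hat u$ be given by Proposition \ref{prop-cloud}, and let $m$ be the value of $\rho(\hat u-u)$ at time $T'$. We apply Lemma \ref{lem-stab} to $(Y,u)$ with $G(t)=\beta((t-T')/\e)m$, where $\beta$ is smooth, vanishes on $(-\infty,-1]$, and $\beta(0)=1$. By (iii) and \eqref{eq-open}, the new solution is admissible for small $\e$. As $\e\to0$, its final density tends to $\rho(T')$ and its final velocity tends to $u(T')+K_\rho m=K_\rho(\rho\hat u)(T')$. Moreover,
\[
\nr{\rho(T')-\rho_1}_{L^2}\lesssim\eta+|B_*|^{1/2},\qquad
\nr{K_\rho(\rho\hat u)(T')-u_1}_{L^2}\leq(\rho_+/\rho_-)^{1/2}\eta,
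\]
with constants depending only on $\varrho$. It remains to apply Proposition \ref{prop-transfer}.
\end{proof}

\section{Transfer of forces through the homogeneous fluid}\label{sec-transfer}

In this section we prove Lemma \ref{lem-stab} and Proposition \ref{prop-transfer}.

\subsection{Well-posedness and stability}

Let $j\geq2$ and let $\rho\geq\rho_-$ be bounded in $L^\infty_tW^{j,6}$. On a bounded time interval, a solution of $\rho\partial_tz-\Delta z+\nabla p=S$, $\Div z=0$, with initial value $z_0$ satisfies
\begin{equation}\label{eq-lin}
\nr z_{L^\infty H^{j+1}}+\nr z_{L^2H^{j+2}}+\nr{\partial_tz}_{L^2H^j}\lesssim\nr{z_0}_{H^{j+1}}+\nr S_{L^2H^j}.
\end{equation}
To see this, we apply $\partial^\beta$ with $|\beta|=i\leq j$ and multiply by $\partial^\beta\partial_tz$. The commutator $[\partial^\beta,\rho]\partial_tz$ vanishes if $i=0$, and is bounded in $L^2$ by $C\nr{\partial_tz}_{H^{i-1}}$ otherwise. An induction on $i$ bounds the first and third terms of \eqref{eq-lin}. The second is then given by the regularity of the stationary Stokes system.

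We use the classical local theory (see \cite{LS,CK}) in the following form.

\begin{proposition}\label{prop-wp}
Consider \eqref{eq-Y} with smooth controls and smooth initial data. We allow an additional term $\mathcal Lu$ in the momentum equation, where $\mathcal L$ is a first order linear differential operator in $x$ with smooth coefficients. We also allow a prescribed smooth divergence $\Div u=h$, of mean zero and compatible with the initial data. Then there is a unique maximal smooth solution. It can be continued as long as $\nr u_{L^\infty H^2}+\nr{\partial_tu}_{L^2H^1}$ stays finite.
\end{proposition}

\begin{proof}
After subtracting $\nabla\Delta^{-1}h$ from $u$, the additional terms are of lower order. Existence and uniqueness follow from the usual iteration, based on \eqref{eq-lin} and on the estimates for transport equations. Assume that the two norms are finite. Stokes regularity gives $u\in L^2W^{2,6}$, hence $Y\in L^\infty W^{2,6}$, and then $u\in L^2H^3$. If $Y\in L^\infty W^{j,6}$ and $u\in L^\infty H^j\cap L^2H^{j+1}$ for some $j\geq2$, then \eqref{eq-lin} gives $u\in L^\infty H^{j+1}\cap L^2H^{j+2}$, and the transport equation gives $Y\in L^\infty W^{j+1,6}$. So all the norms stay finite.
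\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-stab}]
The functions $y=Y-\bar Y$ and $z=u-\bar u-K_\rho G$ have no jumps. Since $\rho K_\rho G-G$ is a gradient, we have $\rho\partial_tz-\Delta z+\nabla p=S$ for some $p$, where
\[
S=\big(\varrho(\bar Y)-\rho\big)(\partial_t\bar u+\bar u\cdot\nabla\bar u)-\rho(u\cdot\nabla u-\bar u\cdot\nabla\bar u)+\Delta K_\rho G+(\partial_t\rho)K_\rho G.
\]
We also have $\partial_ty+u\cdot\nabla y=-(u-\bar u)\cdot\nabla\bar Y$. As long as $\nr y_{H^4}+\nr z_{H^3}\leq1$, this gives
\[
\nr S_{H^2}\lesssim\nr y_{H^4}+\nr z_{H^3}+\nr G_{H^4},\qquad
\frac d{dt}\nr y_{H^4}\lesssim\nr y_{H^4}+\nr z_{H^4}+\nr G_{H^4}.
\]
By \eqref{eq-lin} with $j=2$ and Gronwall's lemma, $\nr y_{H^4}+\nr z_{H^3}\leq C\eta$. For small $\eta$, a continuity argument and Proposition \ref{prop-wp} show that this holds up to time $T$.
\end{proof}

\subsection{A high-frequency potential flow}\label{sec-flow}

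In this paragraph we work in $\R^d$. Let $a\in(0,\frac1{20}]$, let $N$ be a large integer, and set
\[
\Lambda=e^{aN}.
\]
Here and in the next paragraph, \emph{the letter $C$ denotes absolute constants}. In particular they do not depend on $a$. The estimates hold when $N$ is larger than a threshold, which may depend on $a$ and on all the data. Thus any fixed constant and any fixed power of $N$ can be bounded by $\Lambda$.

We write $x_1+ix_2=|x'|e^{i\vartheta}$ and set
\[
Z(x)=\frac{x_1+ix_2}{|x|^2},\qquad s=\log|Z|,\qquad H=\Lambda^3|x|^{2-d}\operatorname{Re}(Z^N),\qquad U=\nabla H.
\]
The function $H$ is the Kelvin transform of a harmonic polynomial. It is harmonic outside the origin and homogeneous of degree $2-d-N$. We have $|Z|\leq1/|x|$ and, for $\frac14\leq|x|\leq2$,
\begin{equation}\label{eq-H}
|\partial^\beta H|\leq C_\beta N^{|\beta|}\Lambda^3|Z|^{N-|\beta|}.
\end{equation}
This explicit decay plays the role of the Agmon estimate of \cite{DR}.

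Let $\zeta\in C_0^\infty(\{\frac14<|x|<2\})$ be equal to $1$ near $\{\frac12\leq|x|\leq\frac32\}$. We define $V$ by
\[
V_i=-\frac1N\sum_j\partial_j\big(\zeta\,(x_jU_i-x_iU_j)\big).
\]
It is divergence-free by antisymmetry. By Euler's identity, $V=U$ near $\{\frac12\leq|x|\leq\frac32\}$.

Let $\chi_0\in C^\infty(\R^d,[0,1])$ vanish for $|x|\leq1-2a$ and be equal to $1$ for $|x|\geq1-a$, with $|\nabla\chi_0|\leq2/a$. We set
\[
W=\chi_0^k\,V,\qquad k=\lceil aN\rceil,
\]
and we denote by $\Phi_t$ the flow of $W$. Finally, let
\[
\Ec=\{x:\ |x|>1-a,\ s(x)>-2a\}.
\]
This open set contains the points $(x_1,0,\dots,0)$ with $1\leq x_1\leq1+a$. Hence finitely many rotations of $\Ec$ cover the shell $\{1\leq|x|\leq1+a\}$.

Since $W$ is exponentially large, Gronwall's lemma alone gives a doubly exponential bound for its flow. The next lemma gives a single exponential, with a rate proportional to $a$.

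\begin{lemma}\label{lem-flow}
The following statements hold for $N$ large enough.
\begin{enumerate}[\rm(i)]
\item $\nr{D\Phi_t}_{C^6}\leq\Lambda^C$ for $|t|\leq1$.
\item If $x\in\Ec$ and $\pm\cos(N\vartheta(x))\geq-\frac12$, then $|\Phi_{\pm1}(x)|<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step On the support of $W$ we have $s\leq3a$, so $\nr W_{C^7}\leq\Lambda^7$ by \eqref{eq-H}. Where $s\leq-4a$ or $|x|\leq1-2a$, we have $|W|+|\nabla W|\leq\Lambda^{-1/2}$. Consider an orbit during a time interval of length at most $1$. Either it stays in this slow region, and then $\int|\nabla W|\,dt\leq1$, or it stays in
\[
\Sigma=\{|x|\geq1-2a,\ s\geq-5a\},
\]
because it has no time to cross the layer $-5a\leq s\leq-4a$.

\step In $\Sigma$ we have $\frac12\leq|x'|\leq|x|\leq e^{5a}\leq\frac32$. We set $c=\cos(N\vartheta)$, $A_0=N\Lambda^3e^{Ns}|x|^{2-d}$ and $A=\chi_0^kA_0$. Then
\[
W=A\Big(c\,\nabla s-\sin(N\vartheta)\nabla\vartheta-\frac{d-2}N\,\frac{c\,x}{|x|^2}\Big).
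\]
We have $|\nabla s|=|\nabla\vartheta|=1/|x'|$, $\nabla s\cdot\nabla\vartheta=x\cdot\nabla\vartheta=0$ and $x\cdot\nabla s=-1$. Along an orbit this gives
\begin{equation}\label{eq-ode}
\begin{gathered}
\frac{dc}{dt}=\frac{NA(1-c^2)}{|x'|^2},\qquad
\frac{d|x|}{dt}=-\Big(1+\frac{d-2}N\Big)\frac{Ac}{|x|},\\
\frac{ds}{dt}=\Big(\frac1{|x'|^2}+\frac{d-2}{N|x|^2}\Big)Ac.
\end{gathered}
\end{equation}
So $c$ is non-decreasing. On the time interval where $|c|\leq\frac12$, the first equation gives $\int A\,dt\leq C/N$. On each of the two remaining intervals, $|x|$ is monotone, has speed at least $A/3$, and stays in $[1-2a,e^{5a}]$. Altogether,
\begin{equation}\label{eq-length}
\int A\,dt\leq Ca.
\end{equation}

\step In $\Sigma$ we have $|U|\leq CA_0$, $|\nabla U|\leq CNA_0$ and $A_0^{1/k}\leq\Lambda^{7/k}\leq e^7$. Hence
\[
|\nabla W|\leq CN\big(A+\chi_0^{k-1}A_0\big)\leq CN\big(A+A^{1-1/k}\big)\leq CN(A+a),
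\]
where we used $A^{1-1/k}\leq a^{-1/k}(A+a)\leq2(A+a)$. With \eqref{eq-length} we get $\int|\nabla W|\,dt\leq CaN$ along every orbit, so $|D\Phi_t|\leq\Lambda^C$ for $|t|\leq1$. For $2\leq l\leq7$, the derivative $D^l\Phi_t$ solves the linearized equation, with a source which is polynomial in the derivatives of $W$ and in the lower derivatives of $\Phi_t$. Duhamel's formula and an induction give (i).

\step We prove (ii) with the sign $+$. The other case follows by changing $(t,c)$ into $(-t,-c)$. The orbit stays in $\Sigma$ and satisfies $c\geq-\frac12$. While $c<0$, both $s$ and $|x|$ vary by at most $C/N$. Afterwards, $s$ is non-decreasing and $|x|$ is non-increasing. Thus $s\geq-2a-C/N$ on $[0,1]$, and $A\geq\Lambda$ whenever $|x|\geq1-a$. By \eqref{eq-length}, the orbit enters $\{|x|<1-a\}$ before time $1$. Then $|\Phi_1(x)|\leq1-a+C/N<1$.
\end{proof}

\subsection{Remote impulses}

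We now produce an impulse in $\Ec$ with a force acting in the unit ball. The flow brings the fluid into this ball, where it receives the impulse, and then takes it back. In the following statement, \eqref{eq-Y} is set on a flat torus of side larger than $4$.

\begin{proposition}\label{prop-kick}
There is an absolute constant $a\in(0,\frac1{20}]$ with the following property. Let $(Y^0,u^0)$ be smooth data with $Y_1^0>0$ on $\overline B(0,2)$, let $(\gamma,f)$ be smooth, and let $m\in C_0^\infty(\Ec,\R^d)$. Then there are times $\e\to0$ and smooth solutions $(Y,u)$ on $[0,\e]$, issued from $(Y^0,u^0)$, with controls $(\gamma+\tilde\gamma,f+\tilde f)$, such that
\[
\supp\tilde\gamma\subset(0,\e)\times B(0,2),\qquad\supp\tilde f\subset(0,\e)\times B(0,1),
\]
and
\[
\sup_{t\in[0,\e]}\nr{Y(t)-Y^0}_{H^4}+\nr{u(\e)-u^0-K_{\varrho(Y^0)}m}_{H^3}\longrightarrow0.
\]
\end{proposition}

\begin{proof}
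We identify vector fields with $1$-forms. We denote by $\dd$ the exterior derivative, by $\iota$ the interior product and by $L_W=\iota_W\dd+\dd\iota_W$ the Lie derivative. Recall that $u\cdot\nabla u=\iota_u\dd u+\frac12\nabla|u|^2$. We set $\e=\Lambda^{-M}$, where $M\geq1$ will be an absolute constant, and we assume that
\begin{equation}\label{eq-rates}
(2M+3)\,a<\tfrac13.
\end{equation}
The constants $C$ below do not depend on $M$.

\step We first describe the expected motion. Let $\sigma$ and $\beta_\pm$ be fixed smooth functions of $t/\e$ such that $\sigma$ has compact support in $(0,\e)$, $|\sigma|\leq1$, $\beta_\pm(0)=0$, $\beta_\pm(\e)=1$, and $\sigma=\pm1$ on the support of $\beta_\pm'$. We set $\alpha=\sigma'$ and we write $\Phi$ for $\Phi_{\sigma(t)}$. A fixed partition of unity in the variable $\cos(N\vartheta)$ gives $m=m_++m_-$, with $\nr{m_\pm}_{C^6}\leq\Lambda$ and $\pm\cos(N\vartheta)\geq-\frac12$ on the support of $m_\pm$. We define the $1$-form
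\[
\mu(t)=\Phi_*\big(\varrho(Y^0)u^0+\beta_+m_++\beta_-m_-\big).
\]
It goes from $\varrho(Y^0)u^0$ to $\varrho(Y^0)u^0+m$, and it satisfies
\begin{equation}\label{eq-mu}
\partial_t\mu+\alpha L_W\mu=\Gamma:=\beta_+'\,(\Phi_1)_*m_++\beta_-'\,(\Phi_{-1})_*m_-.
\end{equation}
By Lemma \ref{lem-flow}, $\nr{\mu(t)}_{C^6}\leq\Lambda^C$ and $\Gamma$ is supported in $(0,\e)\times B(0,1)$.

\step We look for $u$ in the form $r+\alpha V$. As long as $\rho=1$ on $B(0,2)$, we have modulo gradients
\[
\rho(\partial_tu+u\cdot\nabla u)-\Delta u=\rho(\partial_tr+r\cdot\nabla r)-\Delta r+\alpha\,\iota_V\dd r+S[r],
\]
where
\[
S[r]=\alpha'\big(V-\nabla(\zeta H)\big)-\alpha\Delta V+\alpha^2\iota_V\dd V+\alpha\,\iota_r\dd V.
\]
Since $H$ is harmonic, $S[r]$ vanishes for $\frac12\leq|x|\leq\frac32$. It splits into a part $S_{\rm in}[r]$ supported in $\{|x|\leq\frac12\}$ and a part $S_{\rm out}[r]$ supported in $\{|x|\geq\frac32\}$. On the latter set $|Z|\leq\frac23<e^{-1/3}$. By \eqref{eq-H} and \eqref{eq-rates},
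\begin{equation}\label{eq-Sout}
\nr{S_{\rm out}[r]}_{H^2}\leq\e^{-2}\Lambda^3e^{-N/3}\big(1+\nr r_{H^2}\big)\leq1+\nr r_{H^2}.
\end{equation}
Let $(Y,r)$ be the maximal solution, issued from $(Y^0,u^0)$, of
\begin{equation}\label{eq-r}
\begin{cases}
\partial_tY+r\cdot\nabla Y=\gamma,\qquad\Div r=0,\\
\rho(\partial_tr+r\cdot\nabla r)-\Delta r+\alpha\,\iota_W\dd r+S_{\rm out}[r]+\nabla p=f+\Gamma.
\end{cases}
\end{equation}
If it exists on $[0,\e]$ and $Y_1>0$ on $[0,\e]\times\overline B(0,2)$, then $(Y,r+\alpha V)$ solves \eqref{eq-Y} with
\[
\tilde\gamma=\alpha V\cdot\nabla Y,\qquad\tilde f=\Gamma+\alpha\,\iota_{V-W}\dd r+S_{\rm in}[r].
\]
These controls have the required supports, since $V=W$ for $|x|\geq1-a$.

\step We fix $\eta_1\in(0,1]$ such that $\nr{Y-Y^0}_{H^4}\leq\eta_1$ implies $Y_1>0$ on $\overline B(0,2)$. We work on the largest interval $[0,t^*)\subset[0,\e]$ on which the solution exists and
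\begin{equation}\label{eq-boot}
\nr{Y-Y^0}_{H^4}\leq\eta_1,\qquad\nr{r-K_\rho\mu}_{H^3}\leq1.
\end{equation}
There, $r$ and the momentum $n=\rho r$ are bounded by $\Lambda^C$ in $H^3$. Since $n=r$ near the support of $W$, we have modulo gradients
\[
\partial_tn+\alpha L_Wn=\Gamma+\Delta r+R_1,\qquad R_1=f+(\partial_t\rho)r-\rho\,r\cdot\nabla r-S_{\rm out}[r].
\]
Using $\partial_t\rho=\nabla\varrho(Y)\cdot(\gamma-r\cdot\nabla Y)$ and \eqref{eq-Sout}, we get $\nr{R_1}_{H^2}\leq\Lambda^C$. By \eqref{eq-mu}, the form $\theta=\Phi^*(n-\mu)$ vanishes at $t=0$ and satisfies, modulo gradients,
\begin{equation}\label{eq-theta}
\partial_t\theta=\Phi^*(\Delta r+R_1).
\end{equation}
All the terms of size $\e^{-1}$ have disappeared. In particular, $|\int\theta\,dx|\leq\Lambda^C\e$.

\step Let $\xi=\dd\theta$. By \eqref{eq-boot}, $\nr\xi_{H^2}\leq\Lambda^C$. We have $\dd\Delta r=\rho^{-1}\Delta\dd n+R_2$, where
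\[
R_2=[\Delta,\rho^{-1}]\dd n+\Delta\big(\dd(\rho^{-1})\wedge n\big),\qquad\nr{R_2}_{H^1}\leq\Lambda^C.
\]
Moreover $\dd n=\dd\mu+\Phi_*\xi$. The components of $\Phi_*\xi$ are obtained from those of $\xi\circ\Phi^{-1}$ by an invertible matrix. So the operator $\Phi^*\rho^{-1}\Delta\Phi_*$ has a scalar principal part, given by the matrix
\[
\mathsf A=(\rho\circ\Phi)^{-1}(D\Phi^{\mathsf T}D\Phi)^{-1},\qquad\mathsf A\geq\Lambda^{-C},\qquad\nr{\mathsf A}_{W^{2,\infty}}\leq\Lambda^C.
\]
Its lower order terms, applied to $\xi$, are bounded by $\Lambda^C$ in $H^1$. Applying $\dd$ to \eqref{eq-theta}, we thus obtain, componentwise,
\[
\partial_t\xi-\Div(\mathsf A\nabla\xi)=R_3,\qquad\nr{R_3}_{H^1}\leq\Lambda^C.
\]
We take the scalar product with $\xi$ in $H^2$. The contributions of $R_3$ and of the commutators with $\mathsf A$ are bounded by $\Lambda^C\nr\xi_{H^3}$. After Young's inequality,
\[
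\frac d{dt}\nr\xi_{H^2}^2+\Lambda^{-C}\nr\xi_{H^3}^2\leq\Lambda^C.
\]
Hence $\nr\xi_{L^\infty H^2}+\nr\xi_{L^2H^3}\leq\Lambda^C\e^{1/2}$.

\step Let $\theta^\sharp$ be the divergence-free part of $\theta$. Since $\theta-\theta^\sharp$ is exact, so is its push-forward. Therefore $r=K_\rho n=K_\rho(\mu+\Phi_*\theta^\sharp)$. We have $\nr{\theta^\sharp}_{H^{j+1}}\lesssim\nr\xi_{H^j}+|\int\theta\,dx|$, so
\[
\nr{r-K_\rho\mu}_{L^\infty H^3}+\nr r_{L^2H^4}\leq\Lambda^C\e^{1/2}.
\]
The transport equation gives $\frac d{dt}\nr{Y-Y^0}_{H^4}\lesssim1+\nr r_{H^4}$. Finally, for some absolute constant $C_1$,
\begin{equation}\label{eq-final}
\nr{Y-Y^0}_{H^4}+\nr{r-K_\rho\mu}_{H^3}\leq\Lambda^{C_1}\e^{1/2}\qquad\text{on }[0,t^*).
\end{equation}
We choose $M=2C_1+2$, and then $a$ satisfying \eqref{eq-rates}. The right-hand side of \eqref{eq-final} is $\Lambda^{-1}$, which improves \eqref{eq-boot} for large $N$. For fixed $N$, \eqref{eq-r} shows that $\partial_tr$ is bounded in $H^1$, so by Proposition \ref{prop-wp} the solution exists and satisfies \eqref{eq-final} on $[0,\e]$. Since $u(\e)=r(\e)$ and $K_{\rho(\e)}\mu(\e)\to u^0+K_{\varrho(Y^0)}m$ in $H^3$, the result follows as $N\to\infty$.
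\end{proof}

\subsection{Propagation along a chain of balls}

From now on, $a$ is the constant of Proposition \ref{prop-kick}.

\begin{lemma}\label{lem-step}
Let $(Y,u)$ be a smooth solution of \eqref{eq-Y} on $[0,T]\times\T^d$ with controls $(\gamma,f'+f'')$. Let $I\subset[0,T]$ be a compact interval, $x_0\in\T^d$ and $R<\frac14$. Assume that $Y_1>0$ on $I\times\overline B(x_0,2R)$ and that $f''$ is supported in $I\times B(x_0,(1+a)R)$. Then for any $\eta>0$ there is a smooth solution $(\tilde Y,\tilde u)$ with the same initial data which satisfies \eqref{eq-close}, and whose controls are $(\gamma+\tilde\gamma,f'+\tilde f)$ with
\[
\supp\tilde\gamma\subset I\times B(x_0,2R),\qquad\supp\tilde f\subset I\times B(x_0,R).
\]
\end{lemma}

\begin{proof}
By a translation and the parabolic scaling we can take $x_0=0$ and $R=1$, on a torus of side larger than $4$. By a partition of unity, $f''$ is the sum of a force supported in $B(0,1)$ and of finitely many forces supported in rotations of $\Ec$. These can be treated one after the other, so we may assume that $f''$ is supported in $I\times\Ec$.

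We divide $I$ into $J$ equal intervals $I_j$ with midpoints $\tau_j$, and we set
\[
m_j=\int_{I_j}f''(t)\,dt,\qquad G(t)=\sum_{\tau_j\leq t}m_j-\int_0^tf''(t')\,dt'.
\]
Then $G(0)=G(T)=0$ and $\sup_t\nr{G(t)}_{H^4}=O(1/J)$. By Lemma \ref{lem-stab}, for large $J$, the solution with controls $(\gamma,f')$ and jumps $K_\rho m_j$ at the times $\tau_j$ is as close as we wish to $(Y,u)$ in the sense of \eqref{eq-close}. We fix such a $J$.

We replace the last jump by the solution given on $[\tau_J,\tau_J+\e]$ by Proposition \ref{prop-kick}. By Lemma \ref{lem-stab} with $G=0$ and $t_0=\tau_J+\e$, it continues up to time $T$, and the change measured by \eqref{eq-close} tends to $0$ with $\e$. We fix $\e$ small and obtain a solution which is smooth after $\tau_{J-1}$. We remove in the same way the jumps at $\tau_{J-1},\dots,\tau_1$, keeping each time the controls already chosen.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-transfer}]
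Let $(t,x)\in\supp f$ with $x\notin\omega$. There is a path from some $x_0\in\omega$ to $x$ on which $Y_1(t,\cdot)>0$. We choose $R<\frac14$ and a compact interval $I$, neighborhood of $t$ in $[0,T]$, such that $B(x_0,R)\subset\omega$ and, for all times in $I$, $Y_1>0$ on the closed $2R$-neighborhood of the path. We then choose points $x_0,x_1,\dots,x_n=x$ on the path with $|x_{i+1}-x_i|<aR$, so that
\[
B(x_{i+1},R)\subset B(x_i,(1+a)R).
\]
By compactness, $f$ is the sum of a force supported in $[0,T]\times\omega$ and of finitely many forces, each supported in the last cylinder $I\times B(x_n,R)$ of such a chain. With $n$ applications of Lemma \ref{lem-step}, we replace each of them by a force supported in $I\times B(x_0,R)$.

The total number of applications is fixed in advance, and each of them changes the solution as little as we wish in the sense of \eqref{eq-close}. So $Y_1$ stays positive on all the cylinders $I\times\overline B(x_i,2R)$. The union of these cylinders and of $\supp\gamma$ is a compact subset of $\Oc_Y$, so the final solution is admissible by \eqref{eq-open}.
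\end{proof}

\section{A cloud of point sources}\label{sec-cloud}

In this section we prove Proposition \ref{prop-cloud}. Many small balls start near the origin and move to the nodes of a fine lattice, where they exert a sampled version of $F$. Each ball contains a weak source, which keeps the surrounding fluid out. The emitted fluid forms threads which connect the balls to $\omega$. At the end, we restore incompressibility by feeding the sources through these threads.

\subsection{Construction of the correctors}

Let $\varphi\in C_0^\infty(B(0,\frac12))$ be radial with integral $1$, and let $\varphi_\delta=\delta^{-d}\varphi(\cdot/\delta)$. Let $\Theta$ be the smooth radial field on $\R^d$ such that $\Div\Theta=|\mathbb S^{d-1}|\varphi$. Then $\Theta(x)=x/|x|^d$ for $|x|\geq\frac12$. We set $C_0=\nr\Theta_{L^\infty}$. We also fix $\chi_\omega\in C_0^\infty(\omega)$ with integral $1$.

Let $\lambda_0\in(0,1)$ be such that $B_0=B(0,3\lambda_0)$ is contained in $\omega$ and $\bar Y_1(0,\cdot)>0$ on $B_0$. We choose a smooth function $\lambda:[0,T]\to[\lambda_0,1]$ equal to $\lambda_0$ on $[0,t_1/2]$ and to $1$ on $[t_1,T]$. We also choose a smooth curve $X$ with $X=0$ on $[0,t_1]$ and $X'=w$ on $I$. Given $\eta>0$, let $q_0$ be a smooth function such that
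\begin{equation}\label{eq-q}
\eta\leq q_0(t)-\nr{w(t)-X'(t)}_{L^\infty}-|\lambda'(t)|\leq2\eta.
\end{equation}
We fix $t_0\in(0,t_1/2)$ such that
\begin{equation}\label{eq-t0}
t_0\big(\nr w_{L^\infty}+C_0\nr{q_0}_{L^\infty}+1\big)<\lambda_0.
\end{equation}
Let $q$ be smooth, with $0\leq q\leq q_0$, $q=0$ near $t=0$ and $q=q_0$ on $[t_0,T]$.

The remaining parameter is the mesh $\ell$, which is the inverse of an integer and tends to $0$. In this section, implicit constants may depend on everything but $\ell$. We set
\[
(\delta,L)=\begin{cases}(\ell^{3-1/100},\ \ell^{-1/50})&\text{if }d=3,\\(\ell^{100},\ \ell^{-4})&\text{if }d=2.\end{cases}
\]
Let $y_j$ be the $\ell^{-d}$ points of $\ell\Z^d\cap[-\frac12,\frac12)^d$. The centers of the balls are
\[
z_j(t)=\lambda(t)y_j+X(t).
\]
Their mutual distances in $\T^d$ are at least $\lambda_0\ell$. We set $\rr(t,x)=\delta+\min_j|x-z_j(t)|$.

Let $E_1$ and $E_2$ be the periodic Green functions of $\Delta$ and $\Delta^2$, so that $\Delta E_1$ and $\Delta^2E_2$ are both the Dirac mass at $0$ minus $1$. They are smooth away from $0$, and near $0$ they differ from the Euclidean fundamental solutions by smooth functions. The sources are described by
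\[
h=q(t)\,|\mathbb S^{d-1}|\,\delta^{d-1}\sum_j\big(\varphi_\delta(x-z_j)-\chi_\omega(x)\big),\qquad v_1=\nabla E_1*h,
\]
so that $\Div v_1=h$. For the forces we set
\[
\mathsf m=\ell^d\sum_j\varphi_\delta(x-z_j),\qquad
\Psi=\ell^4\,(E_2*\varphi_{\delta/\ell})\Big(\frac{x-X(t)}\ell\Big),\qquad
v_2=(\nabla\Div-\Delta)(\Psi F).
\]
We have $\Div v_2=0$. Since $\Delta^2\Psi=\mathsf m-1$ for $t\geq t_1$ and $F=0$ for $t\leq t_1$, we have modulo gradients
\begin{equation}\label{eq-v2}
-\Delta v_2=(\mathsf m-1)F+Q,\qquad Q=\Delta^2(\Psi F)-F\Delta^2\Psi.
\end{equation}
We set $v=v_1+v_2$, and we denote by $D$ the gradient in $(t,x)$.

\begin{lemma}\label{lem-corr}
The following statements hold uniformly in $t\in[0,T]$ as $\ell\to0$.
\begin{enumerate}[\rm(i)]
\item $v=q\,\Theta((x-z_j)/\delta)+o(1)$ uniformly in $x$, where $z_j$ is a center closest to $x$.
\item $|v|+|Dv|+|Q|\lesssim g_1+g_2$, for some non-negative functions such that
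\[
L\nr{g_1}_{L^{3/2}}+\nr{g_2}_{L^2}\lesssim\ell^{1/2},\qquad\nr{g_1}_{L^2}\lesssim L.
\]
\item The function $g_3=1+|Dv|^2+|D^2v|+|\partial_tQ|$ satisfies $\int g_3|\phi|\lesssim L\nr\phi_{H^1}$ for all $\phi\in H^1(\T^d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step We have $|\nabla^{k+1}E_1*\varphi_\delta(x)|\lesssim(\delta+|x|)^{1-d-k}$. By separation, the sum of $|x-z_i|^{1-d-k}$ over all the centers but the closest one is $O(\ell^{-d-k})$. Hence
\[
v_1=q\,\Theta\Big(\frac{x-z_j}\delta\Big)+O(\delta^{d-1}\ell^{-d}),\qquad
|D^kv_1|\lesssim\delta^{d-1}\big(\rr^{1-d-k}+\ell^{-d-k}\big)\quad(k\leq2).
\]
For $t\geq t_1$ we have $\rr\lesssim\ell$ and, by scaling, $|\nabla^k\Psi|\lesssim\ell^d\rr^{4-d-k}$ for $k=3,4$. The derivatives of $\Psi$ of order at most $2$ are $O(\ell^3/\rr)$ if $d=3$, and $O(\ell^2|\log\ell|)$ if $d=2$. So $v_2$ tends to $0$ uniformly, which gives (i), and
\[
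|v_2|+|Dv_2|+|Q|\lesssim\ell^d\rr^{1-d},\qquad|D^2v_2|+|\partial_tQ|\lesssim\ell^d\rr^{-d}.
\]
We will also use the bounds $\int\rr^{-b}\lesssim\ell^{-d}\delta^{d-b}$ for $b>d$ and $\int\rr^{-d}\lesssim\ell^{-d}|\log\ell|$.

\step Let $d=3$. We take $g_1=\delta^2\rr^{-3}+\delta^2\ell^{-4}+\ell^3\rr^{-2}$ and $g_2=0$. Then $\nr{g_1}_{L^{3/2}}\lesssim\ell^{99/100}$ and $\nr{g_1}_{L^2}\lesssim\ell^{-1/200}$, which gives (ii). Since $\ell^3\leq\delta\leq\rr$, we have $g_3\lesssim1+\delta\rr^{-3}$. Outside the disjoint balls $B^j=B(z_j,\lambda_0\ell/2)$, this is $O(L)$. On $B^j$, the function $\delta\rr^{-3}$ is $O(\delta^{1/2})$ in $L^{6/5}$ and $O(\delta|\log\ell|)$ in $L^1$. Subtracting from $\phi$ its mean on $B^j$ and using the Poincar\'e--Sobolev inequality, we get
\[
\int_{B^j}\delta\rr^{-3}|\phi|\lesssim\delta^{1/2}\nr{\nabla\phi}_{L^2(B^j)}+\delta|\log\ell|\,\ell^{-3/2}\nr\phi_{L^2(B^j)}.
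\]
By the Cauchy--Schwarz inequality, the sum over the $\ell^{-3}$ balls is bounded by a constant times $\big((\delta\ell^{-3})^{1/2}+\delta\ell^{-3}|\log\ell|\big)\nr\phi_{H^1}$. This gives (iii).

\step Let $d=2$. We take $g_1=\delta\rr^{-2}+\delta\ell^{-3}$ and $g_2=\ell^2\rr^{-1}$. Then $\nr{g_1}_{L^{3/2}}\lesssim\ell^{32}$, $\nr{g_1}_{L^2}\lesssim\ell^{-1}$ and $\nr{g_2}_{L^2}\lesssim\ell|\log\ell|^{1/2}$. Finally $g_3\lesssim\rr^{-2}$, which is $O(\ell^{-4})$ in $L^{100/99}$. Since $H^1\subset L^{100}$, this gives (iii).
\end{proof}

\subsection{Estimate of the remainder}

We consider the maximal solution $(Y,\hat u)$ of
\begin{equation}\label{eq-hat}
\begin{cases}
\partial_tY+\hat u\cdot\nabla Y=\gamma,\qquad\Div\hat u=h,\\
\rho(\partial_t\hat u+\hat u\cdot\nabla\hat u)-\Delta\hat u+\nabla p=\mathsf mF,
\end{cases}
\end{equation}
with the same initial data as $(\bar Y,w)$. We set $e=\hat u-w-v$ and $y=Y-\bar Y$. We have no uniform bound on the derivatives of $\rho$, so the proof below does not use them. The differentiation in time which it relies on is classical, see \cite{CK}.

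\begin{proposition}\label{prop-rem}
For $\ell$ small enough, $(Y,\hat u)$ is defined and smooth on $[0,T]$, and
\[
\sup_{t\in[0,T]}\big(\nr e_{L^\infty}+\nr y_{L^2}\big)\xrightarrow[\ell\to0]{}0.
\]
\end{proposition}

\begin{proof}
\step The field $e$ is divergence-free, and it vanishes near $t=0$ by uniqueness. We work on the largest interval on which the solution exists and
\begin{equation}\label{eq-boot2}
\nr e_{L^\infty}+\nr e_{H^1}\leq1.
\end{equation}
There, $\hat u$ and $y$ are uniformly bounded. We set $P=\partial_t(w+v)+\hat u\cdot\nabla\hat u$ and $\bar P=\partial_tw+w\cdot\nabla w$. Since $\Delta v_1$ is a gradient, \eqref{eq-v2} gives, for a new pressure,
\begin{equation}\label{eq-e}
\rho\,e_t-\Delta e+\nabla p=R:=-\rho P+\varrho(\bar Y)\bar P-Q.
\end{equation}
We have $P-\bar P=\partial_tv+\hat u\cdot\nabla(v+e)+(v+e)\cdot\nabla w$, so
\begin{equation}\label{eq-R}
|R|\lesssim g_1+g_2+|e|+|\nabla e|+|y|.
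\end{equation}
In particular $\nr R_{L^2}\lesssim L$. By the Gagliardo--Nirenberg inequality $\nr{\nabla e}_{L^4}^2\lesssim\nr e_{L^\infty}\nr e_{H^2}$ and Stokes regularity,
\begin{equation}\label{eq-H2}
\nr{\nabla e}_{L^4}^2\lesssim\nr e_{H^2}\lesssim\nr{e_t}_{L^2}+L.
\end{equation}

\step We differentiate \eqref{eq-e} in time and multiply by $e_t$. This gives
\begin{multline}\label{eq-et}
\frac12\frac d{dt}\int\rho|e_t|^2+\nr{\nabla e_t}_{L^2}^2\\
=-\int\rho_t\Big(\frac{|e_t|^2}2+P\cdot e_t\Big)+\int\big(-\rho P_t+(\varrho(\bar Y)\bar P)_t-Q_t\big)\cdot e_t.
\end{multline}
Since $\rho_t=-\Div(\rho\hat u)+\rho h+\nabla\varrho(Y)\cdot\gamma$ and $h=\Div v$, we have for any function $\phi$
\[
\Big|\int\rho_t\,\phi\Big|\lesssim\int\big(|\nabla\phi|+(1+|Dv|)|\phi|\big).
\]
Let $\mathsf b=1+|Dv|+|\nabla e|$. From the definition of $P$,
\[
|P|\lesssim\mathsf b,\qquad|\nabla P|\lesssim\mathsf b^2+g_3+|\nabla^2e|,\qquad|P_t|\lesssim\mathsf b^2+g_3+\mathsf b|e_t|+|\nabla e_t|.
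\]
As $\mathsf b^2\lesssim g_3+|\nabla e|^2$, the right-hand side of \eqref{eq-et} is bounded by a constant times
\[
\int\Big(|e_t||\nabla e_t|+\mathsf b|\nabla e_t|+\mathsf b|e_t|^2+g_3|e_t|+\big(|\nabla e|^2+|\nabla^2e|\big)|e_t|\Big).
\]
By Lemma \ref{lem-corr} and \eqref{eq-boot2}, the second and fourth terms are $O(L\nr{e_t}_{H^1})$. By \eqref{eq-H2}, the last one is $O(\nr{e_t}_{L^2}^2+L^2)$. For the third we write
\begin{align*}
\int\mathsf b|e_t|^2&\leq\nr{e_t}_{L^2}^2+\nr{Dv}_{L^{3/2}}\nr{e_t}_{L^6}^2+\nr{\nabla e}_{L^2}\nr{e_t}_{L^4}^2\\
&\lesssim\ell^{1/2}\nr{e_t}_{H^1}^2+\nr{e_t}_{L^2}^{1/2}\nr{e_t}_{H^1}^{3/2}.
\end{align*}
For small $\ell$, Young's inequality then gives
\[
\frac d{dt}\int\rho|e_t|^2+\nr{\nabla e_t}_{L^2}^2\lesssim\nr{e_t}_{L^2}^2+L^2.
\]
By Gronwall's lemma and \eqref{eq-H2},
\begin{equation}\label{eq-high}
\nr e_{L^\infty H^2}+\nr{e_t}_{L^2H^1}\lesssim L.
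\end{equation}

\step We now multiply \eqref{eq-e} itself by $e_t$. With \eqref{eq-R} we get
\[
\int\rho|e_t|^2+\frac d{dt}\nr e_{H^1}^2\lesssim\nr{g_1}_{L^{3/2}}\nr{e_t}_{H^1}+\nr{g_2}_{L^2}^2+\nr e_{H^1}^2+\nr y_{L^2}^2.
\]
On the other hand, $\partial_ty+\hat u\cdot\nabla y=-(v+e)\cdot\nabla\bar Y$. Since $y$ and $v$ are bounded, and $\nr h_{L^1}+\nr v_{L^1}\lesssim\ell^{1/2}$ by Lemma \ref{lem-corr},
\[
\frac d{dt}\nr y_{L^2}^2\lesssim\ell^{1/2}+\nr e_{L^2}^2+\nr y_{L^2}^2.
\]
We add these two inequalities. By \eqref{eq-high}, Lemma \ref{lem-corr} and Gronwall's lemma,
\begin{equation}\label{eq-low}
\nr e_{H^1}^2+\nr y_{L^2}^2\lesssim\ell^{1/2}.
\end{equation}

\step We finally interpolate between \eqref{eq-high} and \eqref{eq-low}. We use $\nr e_{L^\infty}\lesssim\nr e_{H^1}^{1/2}\nr e_{H^2}^{1/2}$ if $d=3$, and $\nr e_{L^\infty}\lesssim\nr e_{H^1}^{99/100}\nr e_{H^2}^{1/100}$ if $d=2$. In both cases $\nr e_{L^\infty}\lesssim\ell^{1/10}$. This improves \eqref{eq-boot2} for small $\ell$. By \eqref{eq-high} and Proposition \ref{prop-wp}, the solution exists and satisfies these estimates on $[0,T]$.
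\end{proof}

\subsection{Feeding the sources}

\begin{proof}[Proof of Proposition \ref{prop-cloud}]
Let $(Y,\hat u)$ be the solution of \eqref{eq-hat}, with $\ell$ small. Since $v$ tends to $0$ in $L^2$, Proposition \ref{prop-rem} gives (i). On $I$ we have $q\leq2\eta$ by \eqref{eq-q}, so $|\hat u-w|\leq2C_0\eta+o(1)$ there. As $\eta$ is arbitrary and $C_0$ depends only on $\varphi$, this gives (ii).

\step Let $\Xi_t$ be the flow of $\hat u$. We claim that
\begin{equation}\label{eq-balls}
B(z_j(t),\delta)\subset\Xi_t(B_0)\qquad\text{for all }j\text{ and all }t\in[0,T].
\end{equation}
For $t\leq t_0$ these balls lie in $B(0,2\lambda_0)$, and by \eqref{eq-t0} no point has moved by $\lambda_0$ or more. This gives the claim for such $t$. Now let $t\geq t_0$, $|x-z_j(t)|=\delta$ and $\mathsf n=(x-z_j(t))/\delta$. Since $|y_j|\leq1$, Lemma \ref{lem-corr}, Proposition \ref{prop-rem} and \eqref{eq-q} give
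\[
\big(\hat u(t,x)-z_j'(t)\big)\cdot\mathsf n\geq q_0-|w-X'|-|\lambda'|-o(1)\geq\frac\eta2.
\]
So no integral curve enters the moving ball after $t_0$. A particle which is in this ball at time $t$ was already in it at time $t_0$, and \eqref{eq-balls} follows.

Since $\gamma_1\geq0$, we have $Y_1(t,\cdot)>0$ on the connected open set $\Xi_t(B_0)$. This set meets $\omega$. Indeed, one of the centers is the origin when $t\leq t_1$, and the centers form a lattice of mesh $\ell$ when $t\geq t_1$. Thus
\[
\mathcal U(t)=\Xi_t(B_0)\cup\omega
\]
is open and connected, $\{t\}\times\mathcal U(t)\subset\Oc_Y$, and $\mathcal U(t)$ contains the supports of $h(t)$ and $\mathsf m(t)$.

\step From now on $\ell$ is fixed. Each time has a neighborhood in $[0,T]$ on which $h(t)$ is supported in a fixed compact subset of a fixed connected open set $\mathcal U'$, with $\overline{\mathcal U'}\subset\mathcal U(t)$. Since $h(t)$ has mean zero, Bogovski\u\i's construction \cite{Bog} gives a smooth field, linear in $h(t)$, with divergence $h(t)$ and with compact support in $\mathcal U'$. With a partition of unity in time, we obtain a smooth field $b$ supported in $\Oc_Y$ such that $\Div b=h$ and $b(0)=0$.

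We set $u=\hat u-b$. Then $\Div u=0$, $u(0)=w(0)$, and $(Y,u)$ solves \eqref{eq-Y} with the controls
\[
\gamma-b\cdot\nabla Y\qquad\text{and}\qquad\mathsf mF-\rho\big(\partial_tb+u\cdot\nabla b+b\cdot\nabla\hat u\big)+\Delta b.
\]
Both are supported in $\Oc_Y$. So $(Y,u)$ is admissible and (iii) holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. A. Agrachev and A. V. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, \emph{J. Math. Fluid Mech.} 7 (2005), 108--152.

\bibitem{Allaire} G. Allaire, Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes~I, \emph{Arch. Rational Mech. Anal.} 113 (1991), 209--259.

\bibitem{BEG} M. Badra, S. Ervedoza and S. Guerrero, Local controllability to trajectories for non-homogeneous incompressible Navier--Stokes equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33 (2016), 529--574.

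\bibitem{Bog} M. E. Bogovski\u\i, Solution of the first boundary value problem for an equation of continuity of an incompressible medium, \emph{Dokl. Akad. Nauk SSSR} 248 (1979), 1037--1040.

\bibitem{CFLMS} F. W. Chaves-Silva, E. Fern\'andez-Cara, K. Le Balc'h, J. L. F. Machado and D. A. Souza, Global controllability of the Boussinesq system with Navier-slip-with-friction and Robin boundary conditions, \emph{SIAM J. Control Optim.} 61 (2023), 484--510.

\bibitem{CK} H. J. Choe and H. Kim, Strong solutions of the Navier--Stokes equations for nonhomogeneous incompressible fluids, \emph{Comm. Partial Differential Equations} 28 (2003), 1183--1201.

\bibitem{Coron} J.-M. Coron, On the controllability of the 2-D incompressible Navier--Stokes equations with the Navier slip boundary conditions, \emph{ESAIM Control Optim. Calc. Var.} 1 (1996), 35--75.

\bibitem{CF} J.-M. Coron and A. V. Fursikov, Global exact controllability of the 2D Navier--Stokes equations on a manifold without boundary, \emph{Russian J. Math. Phys.} 4 (1996), 429--448.

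\bibitem{CMS} J.-M. Coron, F. Marbach and F. Sueur, Small-time global exact controllability of the Navier--Stokes equation with Navier slip-with-friction boundary conditions, \emph{J. Eur. Math. Soc.} 22 (2020), 1625--1673.

\bibitem{CMSZ} J.-M. Coron, F. Marbach, F. Sueur and P. Zhang, Controllability of the Navier--Stokes equation in a rectangle with a little help of a distributed phantom force, \emph{Ann. PDE} 5 (2019); arXiv:1801.01860.

\bibitem{DR} J. Dard\'e and J. Royer, Critical time for the observability of Kolmogorov-type equations, \emph{J. \'Ec. polytech. Math.} 8 (2021), 859--894.

\bibitem{FC} E. Fern\'andez-Cara, Motivation, analysis and control of the variable density Navier--Stokes equations, \emph{Discrete Contin. Dyn. Syst. Ser. S} 5 (2012), 1021--1090.

\bibitem{FGIP} E. Fern\'andez-Cara, S. Guerrero, O. Yu. Imanuvilov and J.-P. Puel, Local exact controllability of the Navier--Stokes system, \emph{J. Math. Pures Appl.} 83 (2004), 1501--1542.

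\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, Exact controllability of the Navier--Stokes and Boussinesq equations, \emph{Russian Math. Surveys} 54 (1999), 565--618.

\bibitem{GH} O. Glass and T. Horsin, Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches, \emph{J. Math. Pures Appl.} 93 (2010), 61--90.

\bibitem{Im} O. Yu. Imanuvilov, Remarks on exact controllability for the Navier--Stokes equations, \emph{ESAIM Control Optim. Calc. Var.} 6 (2001), 39--72.

\bibitem{LS} O. A. Ladyzhenskaya and V. A. Solonnikov, Unique solvability of an initial- and boundary-value problem for viscous incompressible nonhomogeneous fluids, \emph{J. Soviet Math.} 9 (1978), 697--749.

\bibitem{Rissel} M. Rissel, Controllability of Boussinesq flows driven by finite-dimensional and physically localized forces, arXiv:2506.19764 (2025).

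\bibitem{TY} Q. Tao and Y. Yang, Small-time global boundary controllability of chemotaxis--fluid systems under nonnegativity constraints, arXiv:2611.39578 (2026).

\end{thebibliography}

\end{document}
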